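\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\ob}{\mathbf o}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\mg}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Ent}{Ent}

\title[The `true' self-avoiding walk does not trap itself]
{Continuous time `true' self-avoiding random walk on $\Z^d$ does not trap itself}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
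We study the continuous time `true' self-avoiding walk on $\Z^d$, $d\ge2$,
started from zero local time. The rate function has linear odd part and the
strength of the repulsion is arbitrary. We prove that all local times at time
$t$ are bounded by a power of $\log t$. Hence the range is linear in $t$ up to
logarithms, and in the critical dimension $d=2$ the displacement is at least
$t^{1/2}$ up to logarithms, which is the exponent predicted by Amit, Parisi and
Peliti. The result follows from an effective resistance bound valid on all graphs
of bounded degree. The proof estimates the entropy production of a randomly
pinned marginal of the local time profile.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background}

The `true' self-avoiding walk of Amit, Parisi and Peliti \cite{APP} starts on an
empty lattice and is pushed towards the neighbours where it has spent less time.
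Renormalization group arguments \cite{APP,OP} predict that the displacement is of
order $t^{2/3}$ in $d=1$, of order $t^{1/2}$ with a logarithmic correction in
$d=2$, and of order $t^{1/2}$ in $d\ge3$. The rigorous results are of two kinds.

\begin{enumerate}
\item
On $\Z$, some versions of the model have Markovian local times. T\'oth
\cite{T95} used this to obtain the exponent $2/3$ for edge repulsion. T\'oth and
Vet\H o \cite{TV} did the same for site repulsion in continuous time, which is
the model of the present paper. For the limit process and functional limit
theorems see \cite{TW,KP,KMMP}, and for trees see \cite{Ng}. These
Ray\,--\,Knight methods need a graph without cycles.
\item
In higher dimensions, the initial local time is sampled from a Gibbs measure
which makes the environment of the walker stationary. In this regime,
Horv\'ath, T\'oth and Vet\H o \cite{HTV} proved diffusive bounds for $d\ge3$, and
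a central limit theorem for certain rates with linear odd part. For the related
Brownian polymer in $d=2$, T\'oth and Valk\'o \cite{TVa} proved superdiffusive
bounds, and Cannizzaro and Giles \cite{CG} proved an invariance principle at weak
coupling.
\end{enumerate}

The stationary methods do not apply to the empty initial condition, as is pointed
out in \cite{HTV}. To our knowledge, no bound with the predicted exponent has
been proved for the planar walk started from zero local time. A nearly flat
profile has entropy at least of the order of the volume with respect to the Gibbs
measure. For this reason $L^2$ relaxation estimates, such as those studied by
Eberle and L\"orler \cite{EL} on the cycle, do not give the right time scale
either. Away from equilibrium, the fine structure of the profile could drive the
walker up the large scale slope, so that it builds a hill and stays on it.
Grassberger \cite{Gr} observed such self-trapping, with subdiffusive motion, in
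simulations of a small modification of the discrete time planar model.

We prove that this does not happen for the continuous time walk whose rate
function has linear odd part, however strong the repulsion is. We measure the
distance from equilibrium of the part of the profile above a height $h$ by a
Dirichlet form. We then show that the Dirichlet form above a thin layer of
heights is controlled by quantities inside the layer. This forces exponential
decay in $h$.

Entropy production estimates go back to Guo, Papanicolaou and Varadhan
\cite{GPV}, and bounds on the entropy flux into a region by the production at its
boundary to Fritz \cite{Fr}. The way exponential decay is deduced is that of
Saint-Venant's principle \cite{To}. The main new step is the treatment of the
random region where the profile is high. We reveal the height of a site at a rate
that is exponential in that height, so that the layer passes through all spatial
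scales. Revealing a random set of coordinates is known as pinning in other
contexts \cite{Mo,CE}.

The results are stated in the next subsection. Section \ref{sec:main} reduces
Theorem \ref{thm:graph} to three lemmas. Section \ref{sec:position} contains the
application to $\Z^d$, and the lemmas are proved in Section \ref{sec:lemmas}.

\subsection{The random walk considered and the main results}

Let $X(t)$ be a nearest neighbour walk on a connected graph with degrees at most
$d_*$, and let $\ell(t,x)=|\{s\le t:X(s)=x\}|$. In particular
$\ell(0,\cdot)\equiv0$. Given the past, the walker jumps from $x$ to a neighbour
$y$ with rate
\[
w(\ell(t,x)-\ell(t,y)).
\]
As in \cite{TV}, the function $w:\R\to(0,\infty)$ is non-decreasing. Throughout,
we assume that
\begin{equation}\label{eq:gauss}
w(u)-w(-u)=\beta u\qquad\text{for some }\beta>0.
\end{equation}
This is called the Gaussian case in \cite{HTV}. Examples are $w(u)=c+\beta u_+$
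and $w(u)=\beta\log(1+e^u)$. No smallness of $\beta$ is assumed.

\begin{theorem}\label{thm:graph}
There are an absolute constant $\kappa_0$ and a constant $K_0=K_0(w,d_*)$ with
the following property. Suppose that the graph has $N\ge2$ vertices and that all
effective resistances between its vertices are at most $R$. Let $\tau_\dagger$ be
the hitting time of a vertex $\dagger$. Then, for any starting point and any
$K\ge K_0(R+\log N)$,
\[
\PP\Bigl(\max_x\ell(\tau_\dagger,x)\ge K^{\kappa_0}\Bigr)\le e^{-K/4}.
\]
\end{theorem}

A union bound over $\dagger$ gives

\begin{corollary}
The cover time is at most $NK^{\kappa_0}$ with probability at least
$1-Ne^{-K/4}$. In particular, with high probability the walk covers the torus
$(\Z/n\Z)^d$, $d\ge2$, in time $n^d(\log n)^{O(1)}$.
\end{corollary}

On the infinite lattice we obtain the following.

\begin{theorem}\label{thm:lattice}
Let $d\ge2$ and $\kappa=\kappa_0+1$. For the walk on $\Z^d$, almost surely, for
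all large $t$,
\begin{equation}\label{eq:lattice}
\max_x\ell(t,x)\le(\log t)^\kappa,\qquad
\#\{X(s):s\le t\}\ge\frac t{(\log t)^\kappa}.
\end{equation}
If $d=2$, then almost surely
\begin{equation}\label{eq:plane}
\lim_{t\to\infty}\frac1t\,
\Bigl|\Bigl\{s\le t:|X(s)|\ge\frac{t^{1/2}}{(\log t)^\kappa}\Bigr\}\Bigr|=1.
\end{equation}
\end{theorem}

The powers of $t$ in \eqref{eq:lattice} and \eqref{eq:plane} are the predicted
ones. We do not prove an upper bound on the displacement, and we do not identify
the power of the logarithm. Assumption \eqref{eq:gauss} is essential for the
proof, so exponential rates and the discrete time walk are not covered.

\section{The profile above a given height}\label{sec:main}

\subsection{The basic construction}

Replacing $X(t)$ by $X(t/\sqrt\beta)$, we may assume $\beta=1$. Then $w$ is
$1$-Lipschitz and $u_+\le w(u)\le w(0)+u_+$. Put
\[
\eps=e^{-K},\qquad Q=K^3,\qquad W=3KQ,\qquad S=K^\sigma,\qquad T=4KS.
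\]
The absolute constant $\sigma\ge6$ is fixed in Subsection \ref{ss:proof}, and
$K_0$ is taken large after that. In particular $R\le K/4$. Constants $C$ depend
only on $w$ and $d_*$.

A quantity is \emph{polynomial} if it is bounded by $(NK)^c$, and
\emph{negligible} if it is bounded by $(NK)^ce^{-K/2}$, where $c$ depends only on
$\sigma$. We write $A\lesssim B$ if
\[
A\le K^cB+\text{negligible},\qquad\text{with $c$ absolute and independent of }\sigma.
\]
We write $A=O^*(B)$ if $|A|\lesssim B$.

For an arbitrarily oriented edge $e=(x,y)$, put $\nabla f=f_x-f_y$ and
$\bar f=(f_x+f_y)/2$. Let $\Delta f_x=\sum_{y\sim x}(f_y-f_x)$. We have
\[
\nabla(fg)=\bar f\nabla g+\bar g\nabla f,\qquad
\overline{fg}=\bar f\bar g+\tfrac14\nabla f\nabla g,\qquad
\sum_e\nabla f\nabla g=-\sum_xf_x\Delta g_x.
\]
For $f\ge0$ define
\[
\omega(a,b)=(\sqrt a-\sqrt b)^2,\qquad \delta^f_e=\omega(f_x,f_y).
\]
We shall often use
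\begin{equation}\label{eq:hell}
|\nabla f|\le2\sqrt{\bar f\delta^f},\qquad
|\nabla f|\le2\sqrt{f_x\delta^f}+\delta^f .
\end{equation}

To have densities, we perturb the initial condition. Let $\phi_\dagger=0$, let
$\phi_x(0)$, $x\ne\dagger$, be independent and uniform on $[0,\eps]$, and let the
walk be driven by the \emph{heights} $\phi_x(t)=\phi_x(0)+\ell(t,x)$. Stop it at
the first time $\zeta\le NT$ when it hits $\dagger$ or some height reaches $T$.
Since $w$ is Lipschitz, the perturbed and the original walk can be coupled until
$\zeta$ with negligible probability of failure. So it is enough to show that
$q(T)$ is negligible, where
\[
q(a)=\PP\bigl(\max_x\phi_x(\zeta)\ge a\bigr).
\]

Define the occupation measures and the currents
\[
\nu_x=\EE\int_0^\zeta\ind{X(t)=x,\ \phi(t)\in\,\cdot\,}\dd t,\qquad
J_{xy}=w(\phi_x-\phi_y)\nu_x-w(\phi_y-\phi_x)\nu_y .
\]
Then $\nu_\dagger=0$ and each $\nu_x$ has mass at most $T$. By \eqref{eq:gauss},
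\begin{equation}\label{eq:J}
J_{xy}=\nabla\phi\;\nu_x+w(-\nabla\phi)\,\nabla\nu .
\end{equation}
Along a given trajectory $\phi(t)$ is a translate of $\phi(0)$, and all rates are
at most $CT$. Summing over trajectories, we see that $\nu_x$ has a Lebesgue
density bounded by $NT\eps^{-N}e^{CNT^2}$. If $f_x(\phi)$ is bounded and
absolutely continuous in $\phi_x$ with integrable derivative $\partial_xf_x$,
Dynkin's formula reads
\begin{equation}\label{eq:dynkin}
\EE f_{X(\zeta)}(\phi(\zeta))-\EE f_{X(0)}(\phi(0))
=\sum_x\int\partial_xf_x\dd\nu_x-\sum_e\int\nabla f\dd J_e .
\end{equation}

For $h\ge1$ let $\cG_h$ be the $\sigma$-algebra generated by the truncated
profile $\phi\vee h$. Let $g_x$ be the density of $\nu_x$ with respect to
$\nu=\sum_y\nu_y$ on $\cG_h$. We omit $\mathrm d\nu$ from integrals. The central
quantity is the Dirichlet form
\begin{equation}\label{eq:E}
\cE(h)=\sum_e\int\ind{\max_e\phi>h+S}\,\bigl(1+|\nabla(\phi\vee h)|\bigr)\,\delta^g_e .
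\end{equation}
It does not depend on the choice of the dominating measure. It is small if the
truncated profile says little about which end of a high edge the walker occupies.
We split it as $\cE(h)=\cE'(h)+\cE''(h)$, according to whether $\min_e\phi>h$ or
$\min_e\phi\le h$.

\subsection{Technical lemmas}

In this subsection $1\le h\le T-3S$ is fixed and $g$ refers to $\cG_h$. We put
$\phi^*=(\phi-h-S)_+$ and denote by $e^+$ the higher end of the edge $e$.

The first lemma says that a small Dirichlet form excludes large scale slopes.

\begin{lemma}\label{lem:smooth}
There is a Lipschitz function $F=(F_x)$ of $\phi^*$ with $F_\dagger=0$ such that
\begin{equation}\label{eq:F}
(\phi^*-5K)_+\le F\le\phi^*+\eps,\qquad
0\le\partial_xF_x\le R\,(|\Delta F_x|+2\eps),
\end{equation}
and
\[
B:=\sum_e\int g_{e^+}|\nabla F|^2+\sum_x\int g_x|\Delta F_x|\lesssim\cE(h).
\]
\end{lemma}

A \emph{layer} is an interval $I=[b,b+W]\subset[h+2S,h+3S]$. An edge
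\emph{meets} $I$ if the interval between the heights of its ends intersects $I$.
An edge is \emph{steep} if $|\nabla\phi|>10K$. The \emph{cost} of the layer is
\begin{equation}\label{eq:Y}
\begin{split}
Y={}&q(b)+\sum_e\int_{e\text{ meets }I}\bigl(\delta^g+\bar g\,(|\nabla F|^2\wedge1)\bigr)
+\sum_x\int_{\phi_x\in I}g_x|\Delta F_x|\\
&+\sum_e\sum_{x\in e}\int_{e\text{ steep, meets }I,\ \phi_x\ge b}|\nabla\phi|\dd\nu_x .
\end{split}
\end{equation}

\begin{lemma}\label{lem:layer}
We have $q(h+2S)\lesssim\cE(h)/S$ and $\cE''(h+3S)\lesssim\cE(h)/S$. There is a
layer with $Y\lesssim\cE(h)/S$.
\end{lemma}

The third lemma is the main estimate.

\begin{lemma}\label{lem:flux}
For every layer, $\cE'(h+3S)\lesssim Y$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:graph}}\label{ss:proof}

By Lemmas \ref{lem:layer} and \ref{lem:flux},
\[
\cE(h+3S)\le K^{c-\sigma}\cE(h)+\text{negligible},
\]
where $c$ does not depend on $\sigma$. Fix $\sigma\ge c+1$. The initial value
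$\cE(1)$ is polynomial, because $\delta^g\le2\bar g$. After $\lfloor K\rfloor$
iterations we find that $\cE(h)$ is negligible for
$h=1+3\lfloor K\rfloor S\le T-3S$. By Lemma \ref{lem:layer}, $q(T)\le q(h+2S)$ is
negligible too. A negligible quantity is at most $e^{-K/4}$ when $K_0$ is large.
The theorem follows with $\kappa_0=\sigma+2$. \qed

\section{The position of the random walker}\label{sec:position}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $t_n$ be the hitting time of the boundary of the box $[-n,n]^d$. Until
$t_n$, the walk coincides with the walk on the box regarded as a finite graph.
For $d\ge2$, effective resistances in this graph are $O(\log n)$. Apply Theorem
\ref{thm:graph} with $\dagger$ a corner and $K=C\log n$, where $C$ is large. By
the Borel\,--\,Cantelli lemma, almost surely
\[
\max_x\ell(t_n,x)\le(C\log n)^{\kappa_0}\qquad\text{for all large }n.
\]
At time $t$ the total jump rate is at most $2d(w(0)+\beta t)$. So almost surely
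there are $O(t^2)$ jumps by time $t$, and $t_{\lceil t^3\rceil}>t$ for large $t$.
This proves the first bound in \eqref{eq:lattice}. The second follows from
$\sum_x\ell(t,x)=t$.

In the plane, the disc of radius $t^{1/2}(\log t)^{-\kappa}$ contains
$O(t(\log t)^{-2\kappa})$ sites. The time spent there is therefore
$O(t(\log t)^{-\kappa})$, which gives \eqref{eq:plane}.
\end{proof}

\section{Proof of lemmas}\label{sec:lemmas}

\subsection{The smoothed profile}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
Let $F_\dagger=0$, and off $\dagger$ let $F$ solve
\[
-\Delta F=P^+-P^-,\quad P^+=\eps e^{\vartheta},\quad
P^-=\eps(1-e^{-F})e^{-\vartheta},\quad \vartheta=\phi^*-3K-F .
\]
The right-hand side is decreasing in $F$. So this is the Euler\,--\,Lagrange
equation of a strictly convex coercive function, and it has a unique solution,
which is smooth in $\phi^*$. The maximum principle gives $0\le F\le T$. Since
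$P^+P^-\le\eps^2$,
\[
P^++P^-\le|\Delta F|+2\eps\le e^{K/2}.
\]
Hence $\vartheta\le3K/2$ and $e^F\le1+e^{\phi^*-3K/2}$. This gives the first part
of \eqref{eq:F}, as well as $|\vartheta|\le4K$ and $|\nabla\vartheta|\le5K$.

Differentiating the equation in $\phi^*_x$ gives
$(-\Delta+V)F'=(P_x^++P_x^-)\mathbf 1_x$ with a potential $V\ge0$. The Green
function killed at $\dagger$ is at most $R$, and the second part of \eqref{eq:F}
follows.

Now apply \eqref{eq:dynkin} to $F$. Its initial value is at most $\eps$ and its
final value is non-negative, so
\begin{equation}\label{eq:Fdyn}
\sum_e\int\nabla F\dd J_e\le R\sum_x\int g|\Delta F|+\text{negligible}.
\end{equation}
Orient $e=(x,y)$ so that $x=e^+$. We claim that, on $\cG_h$ and up to negligible
terms,
\begin{equation}\label{eq:edge}
\nabla F\,J_e\ge g_x\nabla F\nabla\phi^*-w(0)|\nabla F||\nabla g| .
\end{equation}
If $\phi^*_x=0$, then $|\nabla F|\le\eps$ and both sides are negligible. Let
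$\phi_x^*>0$. If $\phi_y>h$, use \eqref{eq:J}. Here $\nabla\phi\ge\nabla\phi^*$,
with equality unless $\phi_y^*=0$, and in that case $\nabla F\ge-\eps$. If
$\phi_y\le h$, then again $\nabla F\ge-\eps$, and the density of $J_e$ on $\cG_h$
is at least
\[
(\nabla\phi^*+S)g_x-w(0)g_y\ge g_x\nabla\phi^*-w(0)|\nabla g| .
\]
This proves \eqref{eq:edge}.

Write $g_x\nabla\phi^*=g_x\nabla F+\nabla(g\vartheta)-\vartheta_y\nabla g$.
Summation by parts gives
$\sum_e\nabla F\nabla(g\vartheta)=\sum_xg\vartheta(P^+-P^-)$. Considering the
cases $\vartheta>K/2$, $\vartheta<-K/2$ and $|\vartheta|\le K/2$, we find
\[
\vartheta(P^+-P^-)\ge\tfrac K2|\Delta F|-CKe^{-K/2}.
\]
Since $R\le K/4$, \eqref{eq:Fdyn} and \eqref{eq:edge} yield
\[
B\le CK\sum_e\int\ind{\phi^*_{e^+}>0}|\nabla F||\nabla g|+\text{negligible}.
\]
By \eqref{eq:hell} and $|\nabla F|\le\nabla\phi^*+5K$,
\[
CK|\nabla F||\nabla g|\le\tfrac12g_x|\nabla F|^2+C'K^2(1+\nabla\phi^*)\delta^g,
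\]
and the lemma follows.
\end{proof}

\subsection{Choice of the layer}

\begin{proof}[Proof of Lemma \ref{lem:layer}]
Let $x^*$ be the highest site and $\chi=F\wedge1$. If $\phi^*_{x^*}\ge6K$, then
$\chi_{x^*}=1$. As $\chi_\dagger=0$, the resistance bound gives
\[
g_{x^*}\le R\sum_e|\nabla(\chi\sqrt g)|^2
\le2R\sum_e\Bigl(g_{e^+}|\nabla F|^2+\bigl(\ind{\phi^*_{e^+}>0}+\eps\bigr)\delta^g\Bigr).
\]
If the maximal height reaches $h+2S$, then the walker spends time at least
$S-6K$ at the highest site with $\phi^*_{x^*}\ge6K$. Integrating, we get
$(S-6K)\,q(h+2S)\lesssim B+\cE(h)\lesssim\cE(h)$.

Let $h'=h+3S$. For an oriented edge $(x,y)$, let $p_{xy}$ be the probability that
$\phi_x>h'+S$ and $\phi_y\le h'$ at some time. Since $\omega(a,b)\le a+b$, we
have $\cE''(h')\le2T(1+T)\sum p_{xy}$. On the event in question, the walker has
spent time $S/2$ at $x$ with $\phi_x^*-\phi_y^*\ge S/2$, hence with
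$|\nabla F|\ge S/4$. Therefore $\sum p_{xy}\le32B/S^3$, and
$\cE''(h')\lesssim\cE(h)/S$.

For the last statement, sum $Y-q(b)$ over $\lfloor S/(2W)\rfloor$ disjoint
layers. It is enough to show that the sum is $\lesssim B+\cE(h)$. An edge meets
at most $2+|\nabla\phi^*|$ of the layers, and none unless $\phi^*_{e^+}>0$. Also
\[
\bar g\le2g_{e^+}+\delta^g,\qquad
(2+|\nabla\phi^*|)(|\nabla F|^2\wedge1)\le CK|\nabla F|^2 .
\]
This bounds the first line of \eqref{eq:Y}. If a steep edge meets a layer, then
$|\nabla\phi^*|\ge|\nabla\phi|\wedge S$, and so
\begin{equation}\label{eq:steep0}
|\nabla\phi|\le4K|\nabla\phi^*|\le8K|\nabla F| .
\end{equation}
Thus the terms with $x=e^+$ in the second line of \eqref{eq:Y} sum to $O^*(B)$.
The lower end of $e$ contributes only to the layer which contains its height.
Its contribution is at most $|\nabla\phi^*|(2g_{e^+}+2\delta^g)$, which is also
within the bound.
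\end{proof}

\subsection{Random pinning}

The rest of the paper proves Lemma \ref{lem:flux}. We fix a layer and measure
heights from its bottom, so that $I=[0,W]$. We write $T'=T-b$ for the stopping
height and $q$ for the first term in \eqref{eq:Y}.

\subsubsection*{The observation}
Put
\[
\lambda_0(a)=\eps e^{a/Q},\quad \lambda(a)=\lambda_0(a)\ind{a>Q},\quad
\Lambda(a)=\int_{-\infty}^a\lambda,\quad p=1-e^{-\Lambda}.
\]
Note that $0\le\lambda_0-\lambda\le3\eps$ and $\lambda\le\Lambda/Q+3\eps$.

Attach independent standard exponential variables to the sites $x\ne\dagger$. Call
$x$ \emph{pinned} if $\Lambda(\phi_x)$ exceeds its variable. Let $D$ be the set
of pinned sites and $D_0=D\cup\{\dagger\}$. Given $\phi$, sites are pinned
independently with probabilities $p(\phi_x)$. In the dynamics, the site occupied
by the walker becomes pinned at rate $\lambda(\phi_x)$. From now on $\nu_x$,
$\nu$ and $J_e$ include the law of $D$. The \emph{observation} is
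$\ob=(D,\phi|_D)$. When \eqref{eq:dynkin} is applied to a function of $\ob$, the
derivative $\partial_x$ becomes
\[
\cA_x\psi=\ind{x\in D}\,\partial_x\psi
+\ind{x\notin D}\,\lambda(\phi_x)\bigl(\psi(\ob^x)-\psi(\ob)\bigr),
\]
where $\ob^x$ is $\ob$ with $x$ and its height added.

Call a configuration \emph{regular} if $\Lambda(\phi_x)\le K$ for all
$x\notin D$. Then $\lambda(\phi_x)\le1$ and $\phi_x\le KQ$ off $D$. Given $\phi$,
irregular configurations have probability at most $N\eps$. Their mass stays
negligible with the additional weight $\lambda(\phi_x)\ind{x\notin D}$. We discard
them from integrals with respect to $\nu$ without further comment.

\subsubsection*{The reference measure}
Under $\mu$, let $\phi$ be the Gaussian free field with density proportional to
$\exp(-\frac12\sum_e|\nabla\phi|^2)$ and with value $0$ (in the new coordinates)
at $\dagger$. Sites are pinned by the same rule as above. Let
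\[
H_x=\EE_\mu(\phi_x\mid\ob),\qquad
\lambda^\mu_x=\EE_\mu(\lambda(\phi_x)\mid\ob),\qquad
\lambda^H_x=\lambda_0(H_x).
\]
Given $\ob$, the unpinned heights form a free field weighted by
$\exp(-\sum_{x\notin D_0}\Lambda(\phi_x))$. Integration by parts gives
\begin{equation}\label{eq:DH}
\Delta H=\lambda^\mu\qquad\text{off }D_0 .
\end{equation}

For $x\notin D_0$, let $\pi_x$ be the conditional law of $\phi_x$ given $\ob$.
Since $\Lambda$ is convex, Pr\'ekopa's theorem (see \cite{BL}) shows that its
density is $e^{-a^2/2R}$ times a log-concave function. Every law $\pi$ of this
form has variance at most $R$ and satisfies
\begin{equation}\label{eq:lc}
\int e^{s(a-\int a\dd\pi)}\dd\pi\le e^{Rs^2/2},\qquad
\int|k-\operatorname{median}k|\dd\pi\le C\sqrt R\int|k'|\dd\pi
\end{equation}
for all $s\in\R$ and all absolutely continuous $k$; see \cite{Le} and \cite{Bo}.
Hence
\begin{equation}\label{eq:lam}
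\lambda^H-3\eps\le\lambda^\mu\le2\lambda^H\qquad\text{off }D_0.
\end{equation}

Only observations with pinned heights at most $T'$ will matter. For these,
$H\le T$ by \eqref{eq:DH}. Also $H\ge-2\eps RN\ge-1$, since $\Delta H\le2\eps$ on
$\{H<0\}$. Thus $\lambda^\mu\le d_*(T+1)$ off $D_0$, and \eqref{eq:lam} gives
$H\le2KQ$ there. Define
\[
\hat\phi=(\phi\vee0)\wedge W,\qquad \hat H=H\wedge W,\qquad z=\hat\phi-\hat H .
\]
Then $|z|\le W+1$ and $z=0$ on $D_0$. Off $D_0$,
\begin{equation}\label{eq:DHhat}
\Delta\hat H=\lambda^\mu-\tau,\qquad \tau_x=\sum_{y\sim x}(H_y-W)_+ .
\end{equation}
We set $\tau=0$ on $D_0$.

\subsubsection*{The cutoff}
Let $\Phi=F-(b-h-S)$ be the smoothed profile in the new coordinates. Take smooth
non-decreasing functions $\chi_0,\chi_1$ whose first two derivatives are bounded
by an absolute constant, as follows. The function $\chi_0$ equals $0$ below $16K$
and $1$ above $17K$. The function $\chi_1$ is constant below $6K$ and above
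$W-6K$, and it is within $7K$ of $(a\vee0)\wedge W$. Put
\[
\eta=\chi_0(\Phi),\qquad\Psi=\chi_1(\Phi),\qquad\gamma=\eta^2g .
\]
By \eqref{eq:F}, $\eta_x=0$ if $\phi_x\le11K$, and $\eta_x=1$ if $\phi_x\ge22K$.
Moreover $\partial_x\eta_x\ge0$ and $|\Psi-\hat\phi|\le12K$.

For $\xi\in\{\eta,\eta^2,\Psi\}$ we have
\begin{equation}\label{eq:cut}
\sum_e\int\bar g|\nabla\xi|^2+\sum_x\int g_x\bigl(|\Delta\xi_x|+|\partial_x\xi_x|\bigr)\lesssim Y .
\end{equation}
Indeed, $\nabla\xi=0$ on edges which do not meet $I$, and $\chi_i'(\Phi_x)=0$
unless $\phi_x\in I$. If $|\nabla F|\le1$ on all edges at $x$ which meet $I$,
expand $\Delta\xi_x$ by Taylor's formula. Otherwise use $|\Delta\xi_x|\le CW$.
The last term is bounded by \eqref{eq:F}.

Let $E^\circ$ be the set of edges with at most one end in $D$. In a regular
configuration, an edge of $E^\circ$ either meets $I$ or has $\eta=0$ at both
ends. Since $\delta^\gamma\le2\delta^g+4\bar g|\nabla\eta|^2$, we obtain the
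first of the bounds
\begin{equation}\label{eq:basic}
\sum_e\int_{e\in E^\circ\text{ or }e\text{ meets }I}\delta^\gamma\lesssim Y,\qquad
\sum_e\int_{e\text{ steep, meets }I}\bigl(\bar g\dd\nu+\mathrm d|J_e|\bigr)\lesssim Y,\qquad
\sum_x\int\gamma\tau\lesssim Y .
\end{equation}
The second follows from \eqref{eq:steep0} and \eqref{eq:Y}, because upward jumps
have rate at most $w(0)$. For the third, note that an edge from an unpinned site
to a pinned site above $W$ is steep and meets $I$.

\subsubsection*{Marginals}
Let $\mg k$ be the density with respect to $\mu$ of the image of $k\,\nu$ under
$\ob$. Integrals of such densities are taken with respect to $\mu$. Thus
$\int\mg k\psi=\int k\psi$ for functions $\psi$ of $\ob$, and
$\mg{\sqrt{kk'}}\le\sqrt{\mg k\mg{k'}}$. Put
\[
r=\mg\gamma,\qquad m=\mg{\gamma z},\qquad u=m/r,
\]
with $u=0$ where $r=0$. So $u_x$ is the conditional mean of $z_x$ given $\ob$
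under the measure $\gamma_x\nu$. It vanishes on $D_0$, and $|u|\le W+1$. By the
density bound on $\nu_x$, the supremum of $\log(1+r)$ is polynomial. By the
Cauchy\,--\,Schwarz inequality $\delta^r\le\mg{\delta^\gamma}$, so that
\begin{equation}\label{eq:dr}
\int\sum_{E^\circ}\delta^r\lesssim Y .
\end{equation}
For $\psi=(\psi_x(\ob))$ let $\|\psi\|^2=\int\sum_{E^\circ}\bar r\,|\nabla\psi|^2$.

The next lemma rests on \eqref{eq:gauss}. It says that the unobserved part of the
drift averages to a gradient.

\begin{lemma}\label{lem:current}
If $\psi$ is a function of $\ob$ and $|\psi|\le W+1$, then
\[
\Bigl|\int\sum_{E^\circ}\nabla(\eta^2\psi)\dd J
-\int\sum_{E^\circ}\bigl(\bar r\,\nabla\hat H+\nabla m\bigr)\nabla\psi\Bigr|
\le\tfrac14\|\psi\|^2+O^*(Y).
\]
\end{lemma}

\begin{proof}
Call an error admissible if its integral, summed over $E^\circ$, is at most
$\frac1{100}\|\psi\|^2+O^*(Y)$ in absolute value. If
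$\int\sum_{E^\circ}k^2\lesssim Y$, then $K^ck\sqrt{\bar\gamma}\,|\nabla\psi|$ is
admissible. Here $\bar\gamma$ can be replaced by
$\overline{\eta^2}\,\bar g=\bar\gamma-\frac14\nabla\eta^2\nabla g$, because
$\int\sum|\nabla\eta||\nabla g|\lesssim Y$.

Only edges on which $\eta$ is not identically zero contribute, and they meet $I$.
On them we may replace $J$ by $\bar g\nabla\hat\phi$. For steep edges this follows
from \eqref{eq:basic}. The other edges have both heights in $I$. For them
\eqref{eq:J} and \eqref{eq:hell} bound the error by
\[
CK\sqrt{\bar g\delta^g}\,\bigl(\overline{\eta^2}|\nabla\psi|+W|\nabla\eta|\bigr),
\]
which is admissible.

Now write $\nabla(\eta^2\psi)=\overline{\eta^2}\nabla\psi+\bar\psi\nabla\eta^2$.
For the second part, we use
\[
\bar g\bar\psi\nabla\hat\phi=\nabla(g\psi\hat\phi)
+O\bigl(W^2|\nabla g|+W\bar g|\nabla\psi|\bigr).
\]
After multiplication by $\nabla\eta^2=2\bar\eta\nabla\eta$, the error is
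admissible. As $\nabla\eta=0$ off $E^\circ$, the main term sums to
$-\sum_xg\psi\hat\phi\,\Delta\eta^2$. Its integral is $O^*(Y)$ by \eqref{eq:cut}.

Up to an admissible error, the first part is
$\bar\gamma\nabla\hat\phi\nabla\psi$, and
\[
\bar\gamma\nabla\hat\phi=\bar\gamma\nabla\hat H+\nabla(\gamma z)-\bar z\nabla\gamma .
\]
The last term gives an admissible error by \eqref{eq:hell} and \eqref{eq:basic}.
Taking marginals of the other two finishes the proof.
\end{proof}

\subsection{The reference mean follows the profile}

\begin{lemma}\label{lem:mismatch}
$\displaystyle\sum_x\int\ind{|z_x|>25K}\,\gamma_x\bigl(\lambda(\phi_x)+\lambda^H_x\bigr)\lesssim Y$.
\end{lemma}

\begin{proof}
Suppose that $0\le v\le2W$, that $v=0$ on $D_0$, and that
$\Delta v\ge k-k'$ on $\{v>0\}$, where $k,k'\ge0$. Multiply by $\gamma v$, sum by
parts and use \eqref{eq:hell}. This gives
\begin{equation}\label{eq:cacc}
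\frac12\sum_e\bar\gamma|\nabla v|^2+\sum_x\gamma vk
\le2W\sum_x\gamma k'+CW^2\sum_{E^\circ}\delta^\gamma .
\end{equation}

First take $v=(\hat H-\Psi-12K)_+$, $k=\lambda^\mu$ and $k'=\tau+|\Delta\Psi|$.
By \eqref{eq:cut} and \eqref{eq:basic}, $\sum\int\gamma v\lambda^\mu\lesssim Y$.
On $\{z<-25K\}$ we have $v\ge1$ and
$\lambda(\phi)\le\lambda^H\le\lambda^\mu+3\eps$. This settles negative $z$.

For positive $z$, let $A$ solve $-\Delta A=2\lambda(\phi)$ off $D_0$, with $A=0$
on $D_0$. Let $\Sigma$ be the sum of $\Lambda(\phi_y)$ over the distinct sites
which an independent simple random walk visits before it hits $D_0$. Let
$\Sigma_x$ be its mean over the walk started at $x$. The Green function killed on
$D_0$ is at most $R$ on the diagonal, so
\[
A_x\le\frac{2R}Q\,\Sigma_x+6\eps RN .
\]
For fixed $\phi$ and a fixed path, $\Sigma>s$ requires a specified set of sites of
total $\Lambda$-weight greater than $s$ to be unpinned. This has probability at
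most $e^{-s}$. By Jensen's inequality, $\EE(e^{\Sigma_x/2}\mid\phi)\le2$. Hence,
outside an event of conditional probability $2N\eps$, which we may discard, all
$\Sigma_x\le2K$ and $\max A\le1$.

In that case the positive operator $(-\Delta)^{-1}2\lambda(\phi)$, with zero
boundary values on $D_0$, has spectral radius at most $1$. Equivalently,
\begin{equation}\label{eq:poinc}
2\sum_x\lambda(\phi_x)f_x^2\le\sum_e|\nabla f|^2\qquad\text{whenever $f=0$ on }D_0 .
\end{equation}
Take $v=(\Psi-\hat H-A-12K)_+$. On $\{v>0\}$ we have $\hat\phi>H$, and so
$\lambda^\mu\le2\lambda^H\le2\lambda(\phi)+6\eps$. Thus \eqref{eq:cacc} applies
with $k=0$ and $k'=|\Delta\Psi|+6\eps$, and
$\sum\int\bar\gamma|\nabla v|^2\lesssim Y$. Now \eqref{eq:poinc} with
$f=v\sqrt\gamma$ gives $\sum\int\gamma\lambda(\phi)v^2\lesssim Y$. On $\{z>25K\}$
we have $v\ge1$ and $\lambda^H\le\lambda(\phi)+3\eps$, which completes the proof.
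\end{proof}

\subsection{The law of an unpinned height}

Let $x\notin D_0$. Denote by $f(a)=f_x(\ob,a)$ the density with respect to $\mu$
of the image of $\gamma_x\nu$ under $(\ob,\phi_x)$. Then $r_x=\int f\dd\pi_x$.
The probability that $x$ is pinned is the same function of $\phi_x$ under both
measures. Therefore
\begin{equation}\label{eq:f}
f(a)=r_x(\ob^x)\qquad\text{for }\phi_x=a>Q .
\end{equation}

At a pinned site, $r_x$ is absolutely continuous in $\phi_x\in(Q,T')$, and
\begin{equation}\label{eq:ode}
\partial_xr_x=-\sum_{y\sim x}\bigl(\mg{J_{xy}}-r_x(H_x-H_y)\bigr),
\end{equation}
where $\mg{J_{xy}}$ is the density of the image of $J_{xy}$. To see this, apply
\eqref{eq:dynkin} to $\psi(\ob)\ind{X=x}$, with $\psi$ smooth and compactly
supported in $\{x\in D,\ Q<\phi_x<T'\}$. Since $p'=\lambda(1-p)$, we get
\[
\int r_x\Bigl(\partial_x\psi+\frac{p'}p(\phi_x)\psi\Bigr)=\sum_{y\sim x}\int\psi\mg{J_{xy}} .
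\]
On $\{x\in D\}$, the $\mu$-density of $\ob$ has logarithmic derivative
$p'/p+\Delta H_x$ in $\phi_x$. Integration by parts gives \eqref{eq:ode}.

Put
\[
\omega_x=\int\omega(f,r_x)\dd\pi_x\le2r_x,\qquad
\Gamma=\sum_x\int\ind{x\notin D_0}\lambda^H_x\omega_x,
\]
and let $U=[H_x-25K,H_x+25K]$. On $U$, the ratio $\lambda_0/\lambda_x^H$ lies
between $1/2$ and $2$. By \eqref{eq:lc}, $\pi_x(U^c)\le\eps^4$. The
Cauchy\,--\,Schwarz inequality, \eqref{eq:lc} and Lemma \ref{lem:mismatch} give
\begin{equation}\label{eq:tails}
\sum_x\int\ind{x\notin D_0}\int_{U^c}(\lambda+\lambda_x^H)(f+r_x)\dd\pi_x\lesssim Y .
\end{equation}

\begin{lemma}\label{lem:mean}
$\|u\|^2+\Gamma\lesssim Y$.
\end{lemma}

\begin{proof}
We prove that
\begin{equation}\label{eq:two}
\|u\|^2\le CK\,\Gamma+O^*(Y),\qquad \Gamma\le\frac{CK}Q\,\|u\|^2+O^*(Y).
\end{equation}
Both quantities are finite and $Q=K^3$, so the lemma follows.

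\emph{First inequality.} Apply Dynkin's formula to $\eta^2u$. This function jumps
to $0$ when the current site becomes pinned, so no derivative of $u$ is needed.
Its initial value is $0$. Its final value is $0$ in regular configurations. By
\eqref{eq:cut},
\[
\int\sum_{E^\circ}\nabla(\eta^2u)\dd J=-\sum_x\int u\mg{\gamma\lambda(\phi)}+O^*(Y).
\]
Since $m=ru$,
\[
(\bar r\nabla\hat H+\nabla m)\nabla u
=\bar r|\nabla u|^2+\nabla\hat H\nabla m+\bar u\nabla r\,(\nabla u-\nabla\hat H).
\]
By \eqref{eq:DHhat}, $\sum\nabla\hat H\nabla m=-\sum ru(\lambda^\mu-\tau)$. So
Lemma \ref{lem:current}, \eqref{eq:basic} and \eqref{eq:dr} give
\begin{equation}\label{eq:ell}
\tfrac12\|u\|^2\le\sum_x\int|u|\,\bigl|\mg{\gamma(\lambda(\phi)-\lambda^\mu)}\bigr|
+\int\sum_{E^\circ}|\bar u\nabla r\nabla\hat H|+O^*(Y).
\end{equation}

Consider the second term, and put $v=u\sqrt r$. Multiply $-\Delta\hat H\le\tau$
by $(\hat H+1)v^2$, which is non-negative and vanishes on $D_0$, and sum by parts.
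This gives
\[
\sum_e\overline{v^2}\,|\nabla\hat H|^2\le CW^2\sum_e|\nabla v|^2+CW^3\sum_xr\tau .
\]
The integral of the right-hand side is $\lesssim\|u\|^2+Y$. Moreover
\[
|\bar u\nabla r|\le\sqrt{\delta^r}\,(|v_x|+|v_y|)+(W+1)\delta^r .
\]
By Young's inequality and \eqref{eq:dr}, the second term in \eqref{eq:ell} is at
most $\frac14\|u\|^2+O^*(Y)$.

In the first term,
$\mg{\gamma_x(\lambda(\phi_x)-\lambda_x^\mu)}=\int(\lambda-\lambda_x^\mu)(f-r_x)\dd\pi_x$.
The part over $U^c$ contributes $O^*(Y)$ by \eqref{eq:tails}. The part over $U$
is at most $C\lambda_x^H\sqrt{r_x\omega_x}$. Similarly, since
$\int(a-H_x)\dd\pi_x=0$,
\[
r_x|u_x|\le CK\sqrt{r_x\omega_x}+(W+1)\int_{U^c}f\dd\pi_x+\eps r_x .
\]
Multiply the last two bounds, and use $\omega_x\le2r_x$ and \eqref{eq:tails}. The
first term in \eqref{eq:ell} is then at most $CK\Gamma+O^*(Y)$, as required.

\emph{Second inequality.} Sites with $H_x\le2Q$ have $\lambda^H_x\le8\eps$, and
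their contribution to $\Gamma$ is negligible. For the other sites,
$U\subset[3Q/2,W-11K]$. Write $j(f)=\min(f'^2/f,|f'|)$. Let $c$ be a median of
$f$ under $\pi_x(\,\cdot\mid U)$, so that $c\le4r_x$. Apply the second inequality
of \eqref{eq:lc} to this law and to $k=(f-c)|f-c|/(f+c)$. Since
$|k'|\le3|f'||f-c|/(f+c)$, we have $C\sqrt R\,|k'|\le\frac12|k|+C'Kj(f)$. Hence
\[
\int_U\omega(f,c)\dd\pi_x\le\int_U|k|\dd\pi_x\le CK\int_Uj(f)\dd\pi_x .
\]
The triangle inequality in $L^2(\pi_x)$ gives
$\omega_x\le4\int\omega(f,c)\dd\pi_x$. With \eqref{eq:tails}, we obtain
\[
\Gamma\le CK\sum_x\int\ind{x\notin D_0}\int_{3Q/2}^{W-11K}\lambda\,j(f)\dd\pi_x+O^*(Y).
\]
Now pass from $\ob$ to $\ob^x$ by \eqref{eq:f}. The weight $\lambda$ becomes
$\lambda(1-p)/p\le\lambda/\Lambda$, which is at most $C/Q$ above $3Q/2$. Thus
\begin{equation}\label{eq:Gamma}
\Gamma\le\frac{CK}Q\sum_x\int\ind{x\in D,\ \phi_x\le W-11K}\,j(r_x)+O^*(Y),
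\end{equation}
where the derivative in $j(r_x)$ is $\partial_x$.

All edges at such a site $x$ meet $I$, and $\gamma_x=g_x$. The summand in
\eqref{eq:ode} equals
\[
\mg{J_{xy}-g_x\nabla\hat\phi}-\mg{g_xz_y}+r_x(H_y-W)_+ .
\]
The last term, and the part of the first term coming from steep edges, have total
$L^1$ norm $O^*(Y)$ by \eqref{eq:Y} and \eqref{eq:basic}. By \eqref{eq:J}, the
rest of the first term is at most $CK\mg{|\nabla g|}$ in absolute value. Finally,
$\mg{g_xz_y}=r_xu_y+O(W\mg{|\nabla\gamma|})$. By \eqref{eq:hell}, on the set in
\eqref{eq:Gamma},
\[
|\partial_xr_x|\le r_x\sum_{y\sim x}|u_y|+\sqrt{r_xk_x}+k_x,\qquad
\text{where }\sum_x\int k_x\lesssim Y .
\]
Hence $j(r_x)\le C(r_x\sum_{y\sim x}u_y^2+k_x)$. Since $u_x=0$, and $u_y=0$ unless
$(x,y)\in E^\circ$, the second inequality of \eqref{eq:two} follows.
\end{proof}

Let $\Ent(a,b)=a\log(a/b)-a+b$. Elementary calculus gives
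\begin{equation}\label{eq:ent}
\omega(a,b)\le\Ent(a,b)\le C\bigl(1+\log_+(a/b)\bigr)\omega(a,b).
\end{equation}
We can now bound the entropy brought in by new pins.

\begin{lemma}\label{lem:pins}
$\displaystyle\Pi:=\sum_x\int\ind{x\notin D_0}\int\lambda\,\Ent(f+\eps,r_x+\eps)\dd\pi_x\lesssim Y$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:mean} and \eqref{eq:tails}, the same expression with
$\omega(f,r_x)$ in place of $\Ent$ is $\lesssim Y$. It remains to control the
logarithm in \eqref{eq:ent}. It is polynomial, and it vanishes unless $f>r_x$, in
which case $\omega(f,r_x)\le f$. So we may discard any set which is negligible for
the measure $\lambda f\dd\pi_x\dd\mu$. In particular, we may assume $a>Q$ and
$\Lambda(a)\le K$, so that $\lambda(a)\le1$.

During one stay of the walker at an unpinned site $x$, the observation is constant
and $\phi_x$ grows at unit speed. Hence $f(a)\pi_x(a)\le n_x(\ob)$, where
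$\pi_x(a)$ is the Lebesgue density and $n_x\dd\mu$ is the expected number of stays
at $x$ which begin with the given observation. The total mass $\int n_x$ is
polynomial. So the set $\{\eps n_x>r_x+\eps\}$ can be discarded, and outside it
\[
\frac{f(a)+\eps}{r_x+\eps}\le1+\frac1{\eps\,\pi_x(a)} .
\]

We bound $\pi_x(a)$ from below. Let $V(a)=\frac12\sum_{y\sim x}(a-\phi_y)^2$.
Given all other heights, $\phi_x$ has density proportional to $e^{-V-\Lambda}$.
If $k$ is the normal density with mean $H_x$ and variance $1$, it follows that
\[
\pi_x(a)\ge e^{-\Lambda(a)}\,\EE_\mu\bigl(k(\phi_x)e^{V(\phi_x)-V(a)}\bigm|\ob\bigr).
\]
All conditional variances are at most $R$. Jensen's inequality, \eqref{eq:DH} and
\eqref{eq:DHhat} give
\[
-\log\pi_x(a)\le CW^2+(W+1)\lambda_x^\mu\le CW^2(1+\tau_x).
\]
So the logarithm in \eqref{eq:ent} is at most $CW^2(1+\tau_x)$. The term with
$\tau_x$ contributes at most $CW^2\sum\int r\tau\lesssim Y$, and the lemma
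follows.
\end{proof}

\subsection{Entropy production above the layer}

\begin{proof}[Proof of Lemma \ref{lem:flux}]
Put
\[
\rho=r+\eps,\qquad\Theta=\log(\rho/\eps),\qquad
\Theta^*=\max_x\Theta_x,\qquad\theta=\Theta-\Theta^*\le0 .
\]
The function $\Theta$ is non-negative and polynomial. We apply Dynkin's formula to
$\Theta^*+\eta_x^2\theta_x\ge0$. This function equals $\Theta_x$ whenever $x$ is
pinned or can become pinned, so \eqref{eq:ode} provides the regularity needed. Its
initial value is $\Theta^*(\emptyset)\le2K$, since $\mu(D=\emptyset)\ge1/2$. Its
final value is the same, unless some height has reached the layer. Also
$\theta_x\partial_x\eta_x^2\le0$. Therefore
\begin{equation}\label{eq:balance}
\sum_e\int\nabla(\eta^2\theta)\dd J_e\le\sum_x\int\cA_x\Theta_x\dd\nu_x+2Kq .
\end{equation}

Let $\Xi=r-\eps\Theta$, so that $0\le\Xi\le r$ and
$r_x\partial_x\Theta_x=\partial_x\Xi_x$. By \eqref{eq:f},
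\[
\sum_x\int\cA_x\Theta_x\dd\nu_x=\sum_x\int\cA_x\Xi_x\dd\mu+\Pi,
\]
where derivatives are integrated over $\phi_x<T'$. Integrate by parts as in the
proof of \eqref{eq:ode}, and use \eqref{eq:DH} at unpinned sites. The terms with
$p'/p$ cancel. So $\int\cA_x\Xi_x\dd\mu$ equals $-\int\Xi_x\Delta H_x$ plus a
boundary term at $\phi_x=T'$. As $\Xi\le r$, the boundary term is at most the
probability that the walk is stopped by $\phi_x$ reaching $T'$. These
probabilities sum to at most $q$. Replacing $\Xi$ by $r$ costs a negligible error,
so \eqref{eq:balance} and Lemma \ref{lem:pins} give
\begin{equation}\label{eq:balance2}
\sum_e\Bigl(\int\nabla(\eta^2\theta)\dd J_e-\int\nabla r\nabla H\Bigr)\lesssim Y .
\end{equation}

We show that the edges of $E^\circ$ contribute at least $-O^*(Y)$ to the
left-hand side. Let $\psi=\theta\vee(-K)$. On these edges the first integral is
\[
\sum_{x\sim y}\int\ind{(x,y)\in E^\circ}\,w(\phi_x-\phi_y)\,
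(\eta_x^2\theta_x-\eta_y^2\theta_y)\dd\nu_x,
\]
where the sum is over ordered pairs. Replacing $\theta_y$ by $\psi_y$ decreases
it. Replacing $\theta_x$ by $\psi_x$ changes it by a negligible amount, because
$r_x\le\eps\max\rho$ where $\theta_x<-K$.

We have $\nabla\psi=\nabla\log\rho'$ with $\rho'=\rho\vee(\eps\max\rho)$, and
$\int(\rho'-r)$ is negligible. Since $|\nabla\psi|\le K$,
\[
\overline{\rho'}\,|\nabla\psi|^2+\bigl|\overline{\rho'}\,\nabla\psi-\nabla\rho'\bigr|
\le CK^2\delta^{\rho'} .
\]
By \eqref{eq:dr}, it follows that $\|\psi\|^2\lesssim Y$ and
$\int\sum_{E^\circ}|\bar r\nabla\psi-\nabla r|\lesssim Y$. From
$\nabla m=\bar r\nabla u+\bar u\nabla r$ and Lemma \ref{lem:mean}, we also get
$\int\sum_{E^\circ}|\nabla m\nabla\psi|\lesssim Y$. Lemma \ref{lem:current} now
gives
\[
\int\sum_{E^\circ}\nabla(\eta^2\psi)\dd J=\int\sum_{E^\circ}\nabla r\nabla\hat H+O^*(Y).
\]
Here $\hat H$ can be replaced by $H$. The two gradients differ only on edges from
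a pinned site above $W$ to a site outside $D$. These edges are steep and meet $I$,
and the last term of \eqref{eq:Y} bounds the difference.

On an edge with both ends pinned, $\eta=1$ and $\nabla H=\nabla\phi$. Replacing
$r$ by $\rho$, at a negligible cost, turns the integrand in \eqref{eq:balance2}
into
\begin{multline*}
\nabla\log\rho\,\bigl(w(\nabla\phi)\rho_x-w(-\nabla\phi)\rho_y\bigr)-\nabla\rho\nabla\phi\\
=w(\nabla\phi)\Ent(\rho_x,\rho_y)+w(-\nabla\phi)\Ent(\rho_y,\rho_x).
\end{multline*}
By \eqref{eq:ent}, this is at least $(w(0)\vee|\nabla\phi|)\,\delta^\rho$. We
conclude that
\begin{equation}\label{eq:final}
\sum_e\int\ind{e\subset D}\,(1+|\nabla\phi|)\,\delta^r\lesssim Y .
\end{equation}

Finally, return to the original coordinates. In a regular configuration, every
site higher than $h+3S$ is pinned and has $\eta=1$. So, outside a negligible set,
$\phi\vee(h+3S)$ is a function of $\ob$. By the Cauchy\,--\,Schwarz inequality,
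the left-hand side of \eqref{eq:final}, restricted to edges with both ends above
$h+3S$, can only decrease when we pass to image measures under this function. A
change of the measures by a negligible mass costs at most a factor $2$ and a
negligible term. Hence $\cE'(h+3S)\lesssim Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APP} D.~Amit, G.~Parisi and L.~Peliti. Asymptotic behavior of the `true'
self-avoiding walk. \emph{Phys. Rev. B} 27 (1983), 1635--1645.

\bibitem{Bo} S.~G. Bobkov. Isoperimetric and analytic inequalities for
log-concave probability measures. \emph{Ann. Probab.} 27 (1999), 1903--1921.

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the
Brunn\,--\,Minkowski and Pr\'ekopa\,--\,Leindler theorems, including inequalities
for log concave functions, and with an application to the diffusion equation.
\emph{J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{CG} G.~Cannizzaro and H.~Giles. An invariance principle for the 2d
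weakly self-repelling Brownian polymer. arXiv:2403.06730.

\bibitem{CE} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving
mixing bounds for Markov chains. \emph{Proc. FOCS} 2022.

\bibitem{EL} A.~Eberle and F.~L\"orler. Convergence rates of self-repellent
random walks, their local time and Event Chain Monte Carlo. arXiv:2511.23453.

\bibitem{Fr} J.~Fritz. On the diffusive nature of entropy flow in infinite
systems. \emph{Comm. Math. Phys.} 133 (1990), 331--352.

\bibitem{Gr} P.~Grassberger. Self-trapping self-repelling random walks.
arXiv:1708.03270.

\bibitem{GPV} M.~Z. Guo, G.~C. Papanicolaou and S.~R.~S. Varadhan. Nonlinear
diffusion limit for a system with nearest neighbor interactions. \emph{Comm.
Math. Phys.} 118 (1988), 31--59.

\bibitem{HTV} I.~Horv\'ath, B.~T\'oth and B.~Vet\H o. Diffusive limits for
``true'' (or myopic) self-avoiding random walks and self-repellent Brownian
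polymers in $d\ge3$. \emph{Probab. Theory Related Fields} 153 (2012), 691--726.

\bibitem{KMMP} E.~Kosygina, L.~Mar\^ech\'e, T.~Mountford and J.~Peterson.
Functional limit theorems for self-interacting random walks. arXiv:2610.28935.

\bibitem{KP} E.~Kosygina and J.~Peterson. Convergence of rescaled ``true''
self-avoiding walks to the T\'oth\,--\,Werner ``true'' self-repelling motion.
arXiv:2502.10960.

\bibitem{Le} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American
Mathematical Society, 2001.

\bibitem{Mo} A.~Montanari. Estimating random variables from random sparse
observations. \emph{Eur. Trans. Telecommun.} 19 (2008), 385--403.

\bibitem{Ng} T.-M. Nguyen. ``True'' self-avoiding walks on general trees.
arXiv:2604.24389.

\bibitem{OP} S.~P. Obukhov and L.~Peliti. Renormalisation of the `true'
self-avoiding walk. \emph{J. Phys. A} 16 (1983), L147--L151.

\bibitem{T95} B.~T\'oth. The ``true'' self-avoiding walk with bond repulsion on
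$\Z$: limit theorems. \emph{Ann. Probab.} 23 (1995), 1523--1556.

\bibitem{TVa} B.~T\'oth and B.~Valk\'o. Superdiffusive bounds on self-repellent
Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$.
\emph{J. Stat. Phys.} 147 (2012), 113--131.

\bibitem{TV} B.~T\'oth and B.~Vet\H o. Continuous time `true' self-avoiding
random walk on $\Z$. \emph{ALEA} 8 (2011), 59--75.

\bibitem{TW} B.~T\'oth and W.~Werner. The true self-repelling motion.
\emph{Probab. Theory Related Fields} 111 (1998), 375--452.

\bibitem{To} R.~A. Toupin. Saint-Venant's principle. \emph{Arch. Rational Mech.
Anal.} 18 (1965), 83--96.

\end{thebibliography}

\end{document}
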